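\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\df}[1]{\emph{#1}}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cei}[1]{\lceil #1\rceil}
\newcommand{\flo}[1]{\lfloor #1\rfloor}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title{How Hard Is the Task of the Clairvoyant Demon?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Give every row and every column of $\ZZ^{2}$ one of $m$ colors, independently
and uniformly, and delete the points where a row meets a column of the same
color. Let $q(n)$ be the probability that directed paths from the origin get
to distance $n$ but not to infinity. G\'acs bounded $q(n)$ from below by a
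power of $n$ whenever there is percolation. We prove that for all large $m$
there is an exact power law, $q(n)=n^{-\alpha_{m}+o(1)}$, and that
$\alpha_{m}\sim m^{m}\ln m/(2e)$ as $m\to\infty$. The argument contains a new,
short proof that there is percolation for large $m$.
\end{abstract}

\keywords{Dependent percolation, scheduling, power law, renormalization}

\maketitle

\section{Statement of the result}

\subsection{Introduction}

Let $X(0),X(1),\ldots$ and $Y(0),Y(1),\ldots$ be independent random variables,
uniform on the set $\{0,\ldots,m-1\}$ of \df{colors}. Think of $X$ and $Y$ as
the itineraries of two tokens on the complete graph $K_{m}$ with loops. At each
moment a demon, who has read both itineraries to the end, advances one of the
tokens by one step. The demon \df{succeeds} if the tokens never occupy the same
vertex. The following was conjectured by Coppersmith, Tetali and
Winkler~\cite{CTW}. It was proved by G\'acs and, in another way, by Basu,
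Sidoravicius and Sly.

\begin{proposition}[See \cite{GacsWalks,BSS}]\label{p.perc}
For all large $m$, the demon succeeds with positive probability.
\end{proposition}

Our subject is the probability that the demon can last for $n$ steps and must
nevertheless fail in the end.

\subsection{Graph reformulation}

Give column $i$ of the square lattice the color $X(i)$, and row $j$ the color
$Y(j)$. The point $(i,j)$ is \df{white} if $X(i)\ne Y(j)$, and \df{blocked}
otherwise. A \df{path} always moves by unit steps to the right or upward. One
point \df{reaches} another if a path of white points leads from the first to the
second. Let $R$ be the supremum of $i+j$ over the points $(i,j)$ that the origin
reaches. Schedules correspond to paths, so the demon succeeds exactly when
$R=\infty$. We say that \df{there is percolation} if $\Prob(R=\infty)>0$, and
we put
\[
  q(n)=\Prob(n\le R<\infty).
\]

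If steps in all four directions are allowed, four colors suffice for percolation
and the analogue of $q(n)$ decays exponentially~\cite{BBS,Winkler}.
G\'acs~\cite{GacsHard} discovered that the directed model behaves differently:
if there is percolation then $q(n)\ge Cn^{-\alpha}$. His proof allows any
$\alpha>m^{m+2}\ln m$. The multiscale proofs of Proposition~\ref{p.perc} have
error terms that are polynomially small in the scale, but these are not designed
to match a lower bound. To our knowledge, neither the existence of an exponent
for $q(n)$ nor its order of growth in $m$ was known.

\begin{theorem}\label{t.main}
For every sufficiently large $m$ there is a number $0<\alpha_{m}<\infty$ such
that
\[
  q(n)=n^{-\alpha_{m}+o(1)}\qquad(n\to\infty).
\]
Moreover,
\[
  \alpha_{m}=(1+o(1))\,\frac{m^{m}\ln m}{2e}\qquad(m\to\infty).
\]
\end{theorem}

The proof also identifies the exponent: $\alpha_{m}+1$ is the critical order of
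the negative moments of a conditional survival probability, see~\eqref{e.beta}.
An explicit lower bound holds under the hypothesis of~\cite{GacsHard} alone. Its
exponent is smaller than the one obtained there by a factor asymptotic to
$2em^{2}$, and by Theorem~\ref{t.main} it is asymptotically the best possible.

\begin{theorem}\label{t.all}
Let $m\ge4$ and suppose that there is percolation. For every
$\alpha>\frac12m(m-1)^{m-1}\ln m-1$ there is a $c>0$ such that
$q(n)\ge cn^{-\alpha}$ for all $n\ge1$.
\end{theorem}

We do not use Proposition~\ref{p.perc}; it is proved again along the way. We do
not decide whether there is percolation for small $m$, such as $m=4$.

Several ideas are borrowed. The periodic word of Lemma~\ref{l.cyclic} and the
independence step in Lemma~\ref{l.lower} come from~\cite{GacsHard}. Passing
through walls at holes, with slope constraints that change a little from scale
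to scale, follows~\cite{GacsWalks}. Tail bounds for the crossing probability
conditioned on one sequence are central in~\cite{BS,BSS}. Joining directed paths
by planarity is standard, see~\cite{Durrett}. What shortens the present argument
is that the tail bound comes from a stopping time (Lemma~\ref{l.renew}), and
does not have to be carried through the induction.

\section{The proof}

In Section~\ref{s.words} we define a number $\beta$, and in
Section~\ref{s.columns} we bound it from above. Sections~\ref{s.renorm}
and~\ref{s.lower} show that $\alpha_{m}=\beta-1$. Section~\ref{s.size} bounds
$\beta$ from below.

We extend $X$ and $Y$ to negative indices, and assume that in both sequences
every color occurs infinitely often in each direction. Then $R=\infty$ if and
only if the origin reaches every row $j\ge0$. Throughout, $m\ge4$ and
\[
  \eps=(m-1)^{-(m-1)},\qquad \bar\beta=\frac{m\ln m}{2\eps},\qquad
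  \kappa=\cei{\ln^{3}m}.
\]
We use Hoeffding's inequality~\cite{Hoeffding}: a sum of $k$ independent
variables, each confined to an interval of length $d$, deviates from its mean by
at least $t$ in a given direction with probability at most
$\exp(-2t^{2}/(kd^{2}))$.

\subsection{Crossing a word}\label{s.words}

Let $w=w_{1}\cdots w_{h}$ be a word of colors, and let $x\ne y$ be colors.
Condition on $X(0)=x$, $Y(0)=y$ and $Y(1)\cdots Y(h)=w$. Let $P_{xy}(w)$ be the
probability that the origin reaches row $h$, and $N_{xy}(w)$ the expected number
of points that it reaches in this row. Put
\[
  S(w)=\min_{x\ne y}P_{xy}(w),\qquad S^{*}(w)=\max_{x\ne y}N_{xy}(w).
\]

\begin{lemma}\label{l.basic}
Let $w,w'$ be nonempty words, and let $h$ be the length of $w$.
\begin{enumerate}
\item[(a)] $S(w)S(w')\le S(ww')\le S(w)$ and $S(w)\ge2^{-h}$. If some color is
missing from $w$ then $S(w)\ge1/(2m)$.
\item[(b)] Given $Y$, the probability that some point $(i,0)$ with $i\le0$
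reaches column $10mh$ within the rows $0,\ldots,h$ is at most $2^{-h-2}$.
\item[(c)] $S^{*}(ww')\le S^{*}(w)S^{*}(w')$ and $S^{*}(w)\le21m^{3}h\,S(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first column in which row $h$ is reached is a stopping time for $X$.
Starting again from the point reached gives $S(ww')\ge S(w)S(w')$. Clearly
$S(ww')\le S(w)$. If $x\ne w_{1}$, row 1 is reached at once. If $x=w_{1}$, it is
reached unless the first color other than $x$ in $X(1),X(2),\ldots$ is $y$.
So $S(w_{1})\ge\frac{m-2}{m-1}\ge\frac12$, and $S(w)\ge2^{-h}$.

Let $P'$ be the probability that $(0,1)$ reaches row $h$ given $X(0)=x'$, where
$x'\ne w_{1}$ is chosen to maximize it. Once row 1 is reached, the next column
has color $x'$ with probability $1/m$. Hence $S(w)\ge P'/(2m)$. If a color is
missing from $w$ then $P'=1$.

(b) Let $Z_{-1}=0$, and let $Z_{j}$ be the first column after $Z_{j-1}$ that has
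color $Y(j)$. By induction, all points of row $j$ reached from the points
$(i,0)$, $i\le0$, lie strictly to the left of $Z_{j}$. The differences
$Z_{j}-Z_{j-1}$ are independent and geometric with mean $m$, so
$\EE e^{Z_{h}/(2m)}\le2^{h+1}$. For $t\ge0$ this gives
\begin{equation}\label{e.Z}
  \Prob(Z_{h}>10mh+t)\le2^{h+1}e^{-5h-t/(2m)}\le2^{-h-2}e^{-t/(2m)}.
\end{equation}

(c) Whether the origin reaches $(i,h)$ is determined by the columns up to $i$.
Summing over $i$ gives the first inequality. The expected number of points
reached in row 0 is $m$, so in the same way $P_{xy}(w)\le mP'\le2m^{2}S(w)$.
At most $Z_{h}$ points of row $h$ are reached. By~\eqref{e.Z} and (a),
\[
  N_{xy}(w)\le10mh\,P_{xy}(w)+2m\cdot2^{-h-2}\le21m^{3}h\,S(w).\qedhere
\]
\end{proof}

For a function $F$ on words we write $F_{h}=F(Y(1)\cdots Y(h))$, and
$F_{\infty}=\lim_{h}F_{h}$ if the sequence is monotone. Define
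\begin{equation}\label{e.beta}
  \beta=\sup\{\lambda\ge0:\ \sup\nolimits_{h}\EE S_{h}^{-\lambda}<\infty\}.
\end{equation}
For $h\le k\le\infty$ let
$Q_{h,k}=\sum_{x\ne y}\bigl((P_{xy})_{h}-(P_{xy})_{k}\bigr)$. Then
\begin{equation}\label{e.Q}
\begin{gathered}
  S_{h}-S_{k}\le Q_{h,k},\qquad \EE Q_{h,\infty}\le m^{2}q(h),\\
  \EE Q_{h,k}=m^{2}\Prob(\text{the origin reaches row $h$ but not row $k$}).
\end{gathered}
\end{equation}

\begin{lemma}\label{l.renew}
Let $0<a,b<1$. Let $F$ be a function on words that equals $1$ on the empty word,
is at least $a$ on single letters, and satisfies $F(w)F(w')\le F(ww')\le F(w)$.
Let $B_{0}\ge B_{1}\ge\cdots$ be random variables such that $B_{j}$ is a
function of $Y(0),\ldots,Y(j)$, $B_{0}\ge b$, and
$B_{j+k}\ge B_{j}F(Y(j+1)\cdots Y(j+k))$. Then for $0<s\le1$ and all $h,k$,
\begin{align}
  \Prob(B_{h}<abs)&\le\Prob(B_{h}<b)\Prob(F_{h}<s),\label{e.renewB}\\
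  \Prob(F_{h}<(ab)^{k})&\le\Prob(F_{h}<b)^{k}.\label{e.renewF}
\end{align}
\end{lemma}

\begin{proof}
Let $\tau$ be the first $j$ with $B_{j}<b$. If $B_{h}<abs$ then $\tau\le h$,
$B_{\tau}\ge ab$, and
\[
  abs>B_{h}\ge B_{\tau+h}\ge ab\,F(Y(\tau+1)\cdots Y(\tau+h)).
\]
Since $\tau$ is a stopping time, \eqref{e.renewB} follows.
For~\eqref{e.renewF}, take $B_{j}=F_{j}$ and iterate.
\end{proof}

\subsection{Exposing the columns}\label{s.columns}

Fix $Y$ and $X(0)$. Let $A_{0}$ be a finite nonempty set of rows, none of color
$X(0)$, such that $j\in A_{0}$ and $Y(j+1)\ne X(0)$ imply $j+1\in A_{0}$. Let
$A_{i}$ be the set of rows $j$ for which $(i,j)$ is reached from
$\{0\}\times A_{0}$. We call these rows \df{alive} at \df{time} $i$, and we say
that the color $X(i)$ is \df{drawn} at that time. The process \df{dies} at the
first time $\zeta$ with $A_{\zeta}=\emptyset$. Its \df{top} is
$f_{i}=\max A_{i}$, with $f_{i}=-\infty$ for $i\ge\zeta$. A row stays alive
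until its color is drawn, and $Y(f_{i}+1)=X(i)$ for $i<\zeta$.

For $1\le i\le\zeta$, number the colors $0,\ldots,m-1$ in the order of their
first appearance in $Y(f_{i-1}),Y(f_{i-1}+1),\ldots$. The \df{rank} $\rho_{i}$
is the number given to $X(i)$. For $i>\zeta$ put $\rho_{i}=X(i)$. The ranks are
independent and uniform. For $i\le\zeta$, the first appearances of the colors
numbered $0,\ldots,\rho_{i}-1$ are all alive at time $i$, and each later draw
removes at most one of them. Hence
\begin{equation}\label{e.rank}
  f_{i+k}\ge f_{i-1}+\rho_{i}-1-k\qquad(0\le k<\rho_{i}).
\end{equation}
Call the time $i$ \df{high} if $\rho_{i}>\kappa$. A \df{lull} is a run of
$\kappa$ consecutive times none of which is high. If $s<s'$ are successive high
times, $s\le\zeta$ and $s'-s\le\kappa$, then~\eqref{e.rank} gives
\begin{equation}\label{e.high}
  f_{s'-1}-f_{s-1}\ge\rho_{s}-(s'-s)\ge1.
\end{equation}
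A lull starts at a given time with probability $((\kappa+1)/m)^{\kappa}$, which
is at most $e^{-3\kappa}$ for large $m$.

\begin{lemma}\label{l.short}
Let $m$ be large and $1\le h\le e^{\kappa}$. With probability at least $3/4$,
$f_{i}\ge f_{0}+h$ for some $i\le\kappa h$. In particular, $S(w)\ge3/4$ for
every word of length at most $e^{\kappa}$.
\end{lemma}

\begin{proof}
By~\eqref{e.high}, it suffices that time 1 is high and that there is no lull up
to time $\kappa h+1$. This fails with probability at most
$(\kappa+1)/m+(\kappa h+1)e^{-3\kappa}$.
\end{proof}

Much longer words can be hard to cross.

\begin{lemma}\label{l.cyclic}
For every $m\ge4$ and $\lambda>\bar\beta$, the expectation
$\EE S_{mk}^{-\lambda}$ grows exponentially in $k$. In particular,
$\beta\le\bar\beta$.
\end{lemma}

\begin{proof}
Let $Y(j)\equiv j\pmod m$, $X(0)=1$ and $A_{0}=\{0\}$. Define
$d_{i}\in\{-1,\ldots,m-2\}$ by $d_{i}\equiv X(i)-X(i-1)$. These increments are
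independent and uniform. Row $f_{i-1}+1+d_{i}$ has color $X(i)$, so
$f_{i}\le f_{i-1}+d_{i}$.

Divide time into rounds, each ending with its first positive increment. A round
contains at least $m-1$ increments $-1$ with probability $\eps$, and such a
round kills the process. Indeed, follow the residue of $X(i)-Y(j)$ in
$\{1,\ldots,m-1\}$ along a white path. An upward step lowers it by 1, so does a
step to the right with increment $-1$, and a step with increment 0 leaves it
unchanged. It cannot be lowered $m-1$ times.

So if row $mk$ is reached, then either none of the first $2k$ rounds is of this
kind, or their last increments add up to at least $mk$. The last increments are
independent and uniform on $\{1,\ldots,m-2\}$, so their sum has mean $mk-k$.
The word $w=Y(1)\cdots Y(mk)$ therefore satisfies
\[
  S(w)\le e^{-2\eps k}+e^{-k/(m-3)^{2}}\le2e^{-2\eps k}.
\]
It has probability $m^{-mk}$, so
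$\EE S_{mk}^{-\lambda}\ge2^{-\lambda}e^{(2\eps\lambda-m\ln m)k}$.
\end{proof}

\subsection{The upper bound}\label{s.renorm}

In this subsection distances are measured in the maximum norm, and $C$ denotes
absolute constants. The \df{time} of a point now means the sum of its
coordinates. We identify a real function $g$ on an interval of integers with the
sequence of points $(g(t),t-g(t))$. A path is then an integer-valued function
with increments 0 and 1, and two paths cannot exchange their order without
meeting. Call $g$ a \df{$v$-curve} if its increments lie in
$[\frac12-v,\frac12+v]$. A path $\pi$ \df{$r$-follows} $g$ if it is defined on
the whole domain of $g$ and $|\pi-g|\le r$ there.

A \df{scale} is a triple $(\ell,r,v)$ in which the \df{length} $\ell$ is an
integer, $1\le r\le\ell/100$ and $1/8\le v\le1/4$. A point $z\in\ZZ^{2}$ is
\df{good} at this scale if every $v$-curve in $z+[-4\ell,4\ell]^{2}$ is
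$r$-followed by a white path, and \df{bad} otherwise. This depends only on the
rows and columns within distance $5\ell$ of $z$. Let $p$ be the probability that
a given point is bad. The points of $\ell\ZZ^{2}$ are called \df{grid points}.

\begin{lemma}\label{l.glue}
Let $(\ell,r,v)$ be a scale.
\begin{enumerate}
\item[(a)] Let $g$ be a finite $(v-2r/\ell)$-curve such that all grid points
within distance $\ell$ of it are good. Then a white path $2r$-follows $g$.
\item[(b)] For every path $\gamma$ of $\ell$ steps there is a
$\frac1{16}$-curve $\eta$ with the same domain, called a \df{hook}, such that
every path that $2r$-follows $\eta$ meets $\gamma$. It satisfies
$|\eta-\gamma|\le\ell$ and stays within distance $\ell$ of the first point of
$\gamma$.
\item[(c)] For every integer $M\ge1$,
\[
  \Prob(R\ge\ell,\text{ but the origin does not reach row }M\ell)\le CM^{2}p.
\]
\end{enumerate}
\end{lemma}

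\begin{proof}
(a) Count time from the start of $g$. Prolong $g$ with slope $\frac12$ to the
domain $[0,J\ell]$, with the least possible $J\ge2$. For $0\le k\le J-2$, add to
$g$ on $[k\ell,(k+2)\ell]$ the piecewise linear function with values $-r,r,-r$
at $k\ell,(k+1)\ell,(k+2)\ell$. The result is a $v$-curve within distance
$4\ell$ of a good grid point, so a white path $\pi_{k}$ $r$-follows it. We have
$\pi_{k}\ge g\ge\pi_{k+1}$ at time $(k+1)\ell$, and the reverse inequalities at
time $(k+2)\ell$. So we can switch from $\pi_{k}$ to $\pi_{k+1}$ between these
times.

(b) If $\gamma$ increases by at least $\ell/2$, let $\eta$ start at the value
$\gamma+2r$ and have slope $7/16$. At the end
$\eta\le\gamma+2r-\ell/16\le\gamma-2r$, which forces a meeting. Otherwise start
at $\gamma-2r$ with slope $9/16$.

(c) Take a hook for a white path of $\ell$ steps from the origin, and prolong it
with slope $\frac12$ up to time $4M\ell$. If all grid points of
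$[-2\ell,5M\ell]^{2}$ are good, (a) applies to this curve, since
$v-2r/\ell>1/16$. By (b), the origin then reaches row $M\ell$.
\end{proof}

The next lemma passes from one scale to a larger one. Bad points that are far
apart in both coordinates occur independently. So the bad points of a large box
usually lie in one horizontal and one vertical strip, and it is enough to cross
these two strips.

\begin{lemma}\label{l.step}
Let $(\ell,r,v)$ be a scale, let $\delta\ge r/\ell$, and let $N$ and
$\Delta\ge100\ell$ be positive integers. Suppose that
$(L,r',v')=(N\ell,\,9\Delta/\delta,\,v-3\delta)$ is also a scale, and let $p'$
be its probability of a bad point. Let $\phi$ be the probability that no white
path crosses $[0,\Delta)\times[0,40\ell]$ from bottom to top. Then
\[
  p'\le CN^{4}p^{2}+CN(L/\Delta)\phi .
\]
\end{lemma}

\begin{proof}
Good, bad and grid points refer to the smaller scale. Outside an event whose
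probability is bounded as stated, the following hold.
\begin{enumerate}
\item[(i)] No two bad grid points of $[-6L,6L]^{2}$ differ by more than $10\ell$
in both coordinates.
\item[(ii)] For all $y\in\ell\ZZ\cap[-6L,6L]$ and $x\in\Delta\ZZ\cap[-50L,50L]$,
a white path crosses $[x,x+\Delta)\times[y-20\ell,y+20\ell]$ from bottom to top.
The same holds with the coordinates exchanged.
\end{enumerate}
Assume (i) and (ii), and let $g$ be a $v'$-curve in $[-4L,4L]^{2}$. We must find
a white path that $r'$-follows it. On the domain of $g$ such a path lies in
$[-5L,5L]^{2}$, so we may declare all points outside this square white. Then all
grid points outside $[-6L,6L]^{2}$ are good, because the integer part of a curve
is a path. By (i) there is a grid point $(x^{*},y^{*})\in[-6L,6L]^{2}$ such that
every bad grid point is within $10\ell$ of one of the lines $x=x^{*}$ and
$y=y^{*}$.

\emph{Choice of the crossings.} Prolong $g$ to $\ZZ$ with slope $\frac12$. Let
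$t^{*}=x^{*}+y^{*}$. By the symmetry between the coordinates we may assume
$g(t^{*})\le x^{*}$. Put $D=8\Delta/\delta$ and $\bar g=g-D$. Since
$\delta\le1/24$, we have $192\Delta\le D\le L/100$. Let $z_{1}$ be the first
point of $\bar g$ with ordinate at least $y^{*}$, let $z_{2}$ be the first with
abscissa at least $x^{*}$, and let $t_{1},t_{2}$ be their times. Each coordinate
of $\bar g$ grows by between $1/4$ and $3/4$ per step. Hence
$t_{1}\le t^{*}-D$ and $t_{2}\ge t^{*}+D$, the abscissa of $z_{1}$ is at most
$x^{*}-D$, the ordinate of $z_{2}$ is at least $y^{*}+D$, and both points lie in
$[-40L,40L]^{2}$.

By (ii) there are a white path $\gamma_{1}$ from row $y^{*}-20\ell$ to row
$y^{*}+20\ell$ and a white path $\gamma_{2}$ from column $x^{*}-20\ell$ to
column $x^{*}+20\ell$, where $\gamma_{k}$ stays within distance $\Delta$ of
$z_{k}$. The domain of $\gamma_{k}$ lies within $2\Delta$ of $t_{k}$, and
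$|\gamma_{k}-\bar g|\le3\Delta$. Let $\eta_{1},\eta_{2}$ be hooks for the first
and the last $\ell$ steps of $\gamma_{1}$, and let $\eta_{3},\eta_{4}$ be the
same for $\gamma_{2}$. They differ from $\bar g$ by at most $4\Delta$.

\emph{Joining the crossings.} Form three curves, with the pieces agreeing where
they join:
\begin{itemize}
\item $g_{1}$ is $\bar g$ plus a constant, followed by $\eta_{1}$;
\item $g_{2}$ is $\eta_{2}$, then $\bar g$ plus an affine function, then
$\eta_{3}$;
\item $g_{3}$ is $\eta_{4}$, followed by $\bar g$ plus a constant.
\end{itemize}
Let $g_{1}$ begin before, and $g_{3}$ end after, the original domain of $g$. The
affine function changes by at most $8\Delta$ during at least $2D-4\Delta\ge D$
steps, so its slope is at most $\delta$ in absolute value. Thus all three are
$(v-2\delta)$-curves that differ from $\bar g$ by at most $4\Delta$.

Both coordinates increase along a curve, so its position relative to the two
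lines can be read from its endpoints. We find that $g_{1}$ lies to the lower
left of $(x^{*},y^{*})$, $g_{2}$ to the upper left, and $g_{3}$ to the upper
right, each at distance at least $18\ell$ from both lines. By
Lemma~\ref{l.glue}(a), white paths $\pi_{k}$ $2r$-follow the curves $g_{k}$.
The hooks let us pass in turn along $\pi_{1},\gamma_{1},\pi_{2},\gamma_{2},
\pi_{3}$. The resulting white path differs from $g$ by at most
$D+5\Delta\le r'$.
\end{proof}

Say that a scale has \df{strength} $u>1$ if
\[
  p\le e^{-u},\qquad r/\ell\le u^{-2},\qquad v\ge\tfrac18+\tfrac3{u-1}.
\]

\begin{lemma}\label{l.strength}
For every integer $K\ge20$ there is a number $U_{K}$, independent of $m$, with
the following property. Let a scale of length $\ell$ have strength
$u\ge\max(U_{K},m^{1/10})$, and let $u'\in[u+1,3u/2]$ satisfy
\begin{equation}\label{e.cond}
  u^{K+6}\Prob(S_{40\ell}<u^{18-K})\le e^{u-u'}.
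\end{equation}
Then there is a scale of length $\cei{u}^{K}\ell$ and strength $u'$.
\end{lemma}

\begin{proof}
In Lemma~\ref{l.step} take $N=\cei u^{K}$, $\Delta=\cei u^{K-5}\ell$ and
$\delta=u^{-2}$. For large $u$ we have $r'/L\le9u^{-3}\le(u')^{-2}$ and
$v'\ge\frac18+\frac3u\ge\frac18+\frac3{u'-1}$. It remains to bound $p'$.

Let $h=40\ell$, and let $B_{j}$ be the probability, given $Y$, that some point
of $[0,4\ell]\times\{0\}$ reaches row $j$. Apply Lemma~\ref{l.glue}(a) to the
segment from $(\ell,-\ell)$ to $(43\ell,41\ell)$. It shows that
$\EE(1-B_{h})\le Cp$, and so $\Prob(B_{h}<\frac12)\le Cp$. By the stopping
argument of Lemma~\ref{l.basic}(a), Lemma~\ref{l.renew} applies with $F=S$ and
$a=b=\frac12$. With $s=u^{18-K}$ it gives
\[
  \Prob(B_{h}<s/4)\le Cp\Prob(S_{h}<s).
\]
Always $B_{h}\ge2^{-h-1}$. So by Lemma~\ref{l.basic}(b), given $Y$, the
rectangle $[0,500m\ell)\times[0,h]$ is crossed from bottom to top with
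probability at least $B_{h}/2$. Since $m\le u^{10}$, the rectangle
$[0,\Delta)\times[0,h]$ contains at least $u^{K-16}$ disjoint translates of it.
Given $Y$, these are crossed independently. Hence
\[
  \phi\le Ce^{-u}\Prob(S_{h}<s)+e^{-u^{2}/8}.
\]
Lemma~\ref{l.step} and~\eqref{e.cond} now give
$p'\le C_{K}(u^{4K}e^{-u/2}+u^{-1})e^{-u'}$, where $C_{K}$ depends only on $K$.
This is at most $e^{-u'}$ for large $u$.
\end{proof}

\begin{lemma}\label{l.upper}
The following hold for all large $m$.
\begin{enumerate}
\item[(a)] There is an integer $L_{*}$ with $\ln L_{*}\le C\ln^{2}m$ and
$q(L_{*})\le e^{-m^{7}}$.
\item[(b)] There is percolation, $\Prob(S_{h}<\frac12)\le\frac1{16}$ for all
$h$, and $\beta\ge2$.
\item[(c)] $q(n)\le n^{1-\beta+o(1)}$ as $n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_{0}=\cei{m^{1/10}}$ and $\ell_{0}=u_{0}^{4}$. We claim that the scale
$(\ell_{0},u_{0}^{2},\frac14)$ has strength $u_{0}$. Given $Y$, the columns of
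$[-5\ell_{0},5\ell_{0}]^{2}$ contain a blocked point independently, each with
probability at most $11\ell_{0}/m$. The probability that at least $u_{0}$ of
them do is at most $(121\ell_{0}^{2}/m)^{u_{0}}\le\frac12e^{-u_{0}}$. The same
holds for rows. Outside these two events the square has fewer than $u_{0}^{2}$
blocked points. Then for any $\frac14$-curve $g$ in
$[-4\ell_{0},4\ell_{0}]^{2}$, one of the disjoint paths $\flo g+i$,
$0\le i<u_{0}^{2}$, is white. This proves the claim.

Put $u_{k+1}=3u_{k}/2$ until the first index $k_{*}$ with $u_{k_{*}}\ge m^{8}$,
and $u_{k+1}=u_{k}+1$ for $k\ge k_{*}$. Put $\ell_{k+1}=\cei{u_{k}}^{50}\ell_{k}$
and $L_{*}=\ell_{k_{*}}$. Then $k_{*}\le C\ln m$, so $\ln L_{*}\le C\ln^{2}m$
and $40L_{*}\le e^{\kappa}$. We show by induction that there is a scale of
length $\ell_{k}$ and strength $u_{k}$, by checking~\eqref{e.cond} with $K=50$.

For $k<k_{*}$ the left side of~\eqref{e.cond} vanishes by Lemma~\ref{l.short}.
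Let $k\ge k_{*}$. Lemma~\ref{l.glue}(c), applied to the scales already
constructed, gives
\begin{equation}\label{e.survive}
  \Prob(R\ge L_{*},\text{ row $40\ell_{k}$ is not reached})
  \le C\sum_{j=k_{*}}^{k}u_{j}^{100}e^{-u_{j}}\le e^{-m^{7}}.
\end{equation}
Since $S_{L_{*}}\ge3/4$, \eqref{e.Q} and Markov's inequality yield
$\Prob(S_{40\ell_{k}}<\frac12)\le4m^{2}e^{-m^{7}}\le\frac1{16}$.
By~\eqref{e.renewF} with $a=b=\frac12$,
\begin{equation}\label{e.square}
  \Prob(S_{40\ell_{k}}<s)\le16s^{2}\qquad(0<s\le1).
\end{equation}
So the left side of~\eqref{e.cond} is at most $16u_{k}^{-8}\le e^{-1}$, and the
induction continues. Letting $k\to\infty$ in these estimates gives (a) and (b);
note that $\Prob(R\ge L_{*})\ge\frac34(1-\frac1m)$ by Lemma~\ref{l.short}.

For (c), fix $m$ and numbers $\theta,\lambda$ with $1<\theta+1<\lambda<\beta$.
By~\eqref{e.beta}, $\Prob(S_{h}<s)=O(s^{\lambda})$ uniformly in $h$. Choose
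$K\ge20$ with $K+6+\lambda(18-K)<-\theta K$. Then~\eqref{e.cond} holds with
$u'=u+\theta K\ln\cei u$ for all large $u$ and every $\ell$. Start from one of
the above scales with sufficiently large strength, and iterate
Lemma~\ref{l.strength} with these parameters. We get new sequences
$\ell_{k},u_{k}$ for which $\ell_{k}^{\theta}e^{-u_{k}}$ is constant. In
particular $\ell_{k+1}/\ell_{k}=O(\ln^{K}\ell_{k})$. By Lemma~\ref{l.glue}(c),
\[
  q(\ell_{k})\le C\sum_{j\ge k}(\ell_{j+1}/\ell_{j})^{2}e^{-u_{j}}
  \le\ell_{k}^{-\theta+o(1)}.
\]
As $q$ is decreasing, $q(n)\le n^{-\theta+o(1)}$. Finally let $\theta$ tend to
$\beta-1$.
\end{proof}

\subsection{The lower bound}\label{s.lower}

Constants in this subsection may depend on $m$ and on the exponents chosen. To
match Lemma~\ref{l.upper}(c) we need words that are hard to cross and also
short, so that they fit into $n$ rows in nearly $n$ disjoint ways. The next
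lemma will provide them.

\begin{lemma}\label{l.finite}
Let $m$ be large and $\lambda>\beta$. Then $\EE(S_{h}^{*})^{-\lambda}>1$ for
some $h\ge1$.
\end{lemma}

\begin{proof}
Otherwise $\EE S_{h}^{-\lambda}=O(h^{\lambda})$ by Lemma~\ref{l.basic}(c). Let
$t=1/(4\lambda)$, and choose $\lambda_{0}<\beta$ so close to $\beta$ that
$\nu_{1}=(1-t)\lambda_{0}+t\lambda>\beta$. H\"older's inequality gives
$\EE S_{h}^{-\nu_{1}}=O(h^{1/4})$. Fix $\nu\in(\beta,\nu_{1})$. We show that the
finite numbers $M_{h}=\EE S_{h}^{-\nu}$ are bounded, contrary to~\eqref{e.beta}.

Cut $Y(1),Y(2),\ldots$ into blocks of length $\ell$, and let $I$ be the number
of blocks before the first one with $S\ge\frac12$. By Lemma~\ref{l.upper}(b),
$\Prob(I\ge i)\le16^{-i}$. Another use of H\"older's inequality gives
\[
  \sum_{i\ge0}\EE[S_{i\ell}^{-\nu};\,I\ge i]
  \le1+\sum_{i\ge1}O((i\ell)^{1/4})\,16^{-i(1-\nu/\nu_{1})}=O(\ell^{1/4}).
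\]
On $\{I=i\}$ we use
$S_{h}\ge S_{i\ell}\,S(Y(i\ell+1)\cdots Y(i\ell+h))$. By independence,
\[
  M_{h}\le O(\ell^{1/4})\,\EE[S_{h}^{-\nu};\,S_{\ell}\ge\tfrac12].
\]
Let $\tau$ be the first $j$ with $S_{j}<\frac14$. If $\tau<\infty$ then
$S_{h}\ge\frac18S(Y(\tau+1)\cdots Y(\tau+h))$, and if $S_{\ell}\ge\frac12$ then
$\tau>\ell$. Therefore
\[
  \EE[S_{h}^{-\nu};\,S_{\ell}\ge\tfrac12]
  \le4^{\nu}+8^{\nu}\Prob(S_{\ell}\ge\tfrac12,\ \tau<\infty)\,M_{h}.
\]
By~\eqref{e.Q} the last probability is at most $4m^{2}q(\ell)$, which is
$O(\ell^{-1/2})$ by Lemma~\ref{l.upper}. Thus
$M_{h}\le O(\ell^{1/4})+O(\ell^{-1/4})M_{h}$ uniformly in $h$. One sufficiently
large $\ell$ gives a bound on all $M_{h}$.
\end{proof}

\begin{lemma}\label{l.lower}
Let $m\ge4$ and $P_{0}=\Prob(R=\infty)>0$. If $\lambda>1$ and
$\EE(S_{h}^{*})^{-\lambda}>1$ for some $h\ge1$, then there is a $c>0$ with
$q(n)\ge cn^{1-\lambda}/\ln n$ for all large $n$.
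\end{lemma}

\begin{proof}
Let $\Sigma_{j}$ be the sum of $-\ln S^{*}$ over $j$ independent random words of
length $h$. The number of its possible values grows polynomially in $j$, while
$\EE e^{\lambda\Sigma_{j}}$ grows exponentially. So there are $j$ and $t$ with
$\Prob(\Sigma_{j}=t)>e^{-\lambda t}$, and necessarily $t>0$. Put
$s=P_{0}/(84m^{3}n)$ and $k=\cei{t^{-1}\ln(1/s)}$. By Lemma~\ref{l.basic}(c), a
random word of length $kjh=O(\ln n)$ has $S^{*}\le s$ with probability at least
$e^{-\lambda kt}\ge e^{-\lambda t}s^{\lambda}$.

Place $\flo{n/(kjh)}$ disjoint blocks of this length in the rows $(n,2n]$, and
let $\cE$ be the event that one of them has $S^{*}\le s$. Then
$\Prob(\cE)\ge c'n^{1-\lambda}/\ln n$ for some $c'>0$. On $\cE$,
Lemma~\ref{l.basic}(c) gives
$\Prob(R=\infty\mid Y)\le21m^{3}\cdot2n\cdot s=P_{0}/2$. The event $\cG$ that
the origin reaches row $n$ is independent of $\cE$ and has probability at least
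$P_{0}$. Hence
\[
  q(n)\ge\Prob(\cE\cap\cG)-\Prob(\cE,\ R=\infty)\ge\tfrac12P_{0}\Prob(\cE).
  \qedhere
\]
\end{proof}

\subsection{The size of the exponent}\label{s.size}

We now show that the periodic word of Lemma~\ref{l.cyclic} is asymptotically the
cheapest obstacle. There are three ingredients. Whatever $Y$ is, the process of
Section~\ref{s.columns} dies at rate at most about $\eps$ per column. It gains
at least about $m/2$ rows per column. And its death rate is negligible except in
stretches of $Y$ that cost a factor $m^{-1+o(1)}$ in probability per row.

Here $m$ is large, and $o(1)$ refers to $m\to\infty$, uniformly in everything
else. Time again means the number of the column. A time $i$ is a \df{record} if
$f_{i}>f_{t}$ for all $0\le t<i$; in particular 0 is a record. Call $A_{i}$
\df{ripe} if for every color $c\ne X(i)$, the highest row $j\le f_{i}$ of color
$c$ belongs to $A_{i}$.

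\begin{lemma}\label{l.ripe}
Let $i>0$ be a record. Suppose that $A_{0}$ is ripe, or that $A_{0}=[0,f_{0}]$
and all colors occur in the rows $[0,f_{i}]$. Then $A_{i}$ is ripe.
\end{lemma}

\begin{proof}
Let $c\ne X(i)$, and let $j\le f_{i}$ be the highest row of color $c$. Under
either hypothesis, $j\in A_{0}$ or $j>f_{0}$. (If $c=X(0)$ then $j>f_{0}$,
because $Y(f_{0}+1)=X(0)$.) Take a white path from $\{0\}\times A_{0}$ to
$(i,f_{i})$. In every column $t<i$ of color $c$ it lies below row $j$, since
otherwise it could climb to row $f_{i}$ in that column. So if $c$ occurs in the
columns $0,\ldots,i$, the path visits row $j$ after the last occurrence. If $c$
does not occur, row $j$ is alive at time 0 or is visited by the path. In all
cases it remains alive until time $i$.
\end{proof}

For ripe $A_{0}$ we use the following notation. Let $c_{0}=X(0)$. List the other
colors as $c_{1},\ldots,c_{m-1}$ so that their highest rows not above $f_{0}$
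are
\[
  f_{0}=j_{1}>j_{2}>\cdots>j_{m-1}.
\]
These rows belong to $A_{0}$, and the rows in $(j_{k},f_{0}+1]$ carry only the
colors $c_{0},\ldots,c_{k-1}$.

\begin{lemma}\label{l.death}
Let $A_{0}$ be ripe.
\begin{enumerate}
\item[(a)] The probability that there is no record after time $0$ is at most
$(1+o(1))\eps$.
\item[(b)] The probability that there is no record after time $0$, that
$\zeta\le e^{\kappa}$, and that some color occurs more than $2\kappa$ times
among $X(1),\ldots,X(\zeta)$, is at most $e^{-\kappa/3}\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
A color is \df{old} once it has occurred in $X(0),X(1),\ldots$, and \df{new}
until then. Let $\sigma_{0}=0$, let $\sigma_{k}$ be the $k$th positive time at
which a new color is drawn, and call $(\sigma_{k-1},\sigma_{k}]$ \df{stage} $k$.
Let $\cF$ be the event that there is no record in $(0,\sigma_{m-1}]$.

Suppose that stage $k$ begins with old colors $c_{0},\ldots,c_{k-1}$ and with no
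positive record so far. Row $j_{k}$ is alive up to time $\sigma_{k}-1$, and the
color $X(\sigma_{k})$ does not occur in the rows $(j_{k},f_{0}+1]$. So the stage
contains a record unless
\begin{equation}\label{e.stage}
  f_{\sigma_{k}-1}=j_{k}\quad\text{and}\quad X(\sigma_{k})=c_{k}.
\end{equation}
By induction, \eqref{e.stage} holds for all $k$ on $\cF$.

(a) Let $s=m-k$ be the number of new colors during stage $k$. Consider the
histories as above, still without a positive record, in which stage $k$ is not
yet over and the top is $j_{k}$. Let $\pi$ be the supremum, over these, of the
conditional probability that the stage ends without a record. If the next rank
is 0, the stage ends. If it is 1, the top stays at $j_{k}$. If it is $r+1\ge2$
and no record results, then rows of $r$ different old colors become alive above
$j_{k}$. For the top to return to $j_{k}$ within the stage, all these colors
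must be drawn before any new one, which has probability $\binom{r+s}{s}^{-1}$.
Thus
\[
  \pi\le\frac1m+\frac{1+\theta_{s}}{m}\,\pi,\qquad\text{where }
  \theta_{s}=\sum_{r=1}^{m}\binom{r+s}{s}^{-1}.
\]
Here $\theta_{1}\le\ln(m+1)$, and $\theta_{s}\le1/(s-1)$ for $s\ge2$. So
$\pi\le1/(m-1-\theta_{s})$. By~\eqref{e.stage}, a stage without a record passes
through such a history. Therefore
\[
  \Prob(\cF)\le\prod_{s=1}^{m-1}\frac1{m-1-\theta_{s}}
  =\Bigl(1+O\Bigl(\frac{\ln m}{m}\Bigr)\Bigr)\eps .
\]

(b) The first equality in~\eqref{e.stage} implies $X(\sigma_{k}-1)=Y(j_{k}+1)$.
So on $\cF$, the word drawn in stage $k$ is either $c_{k}$ alone, or a word in
the $k$ old colors followed by the two letters $Y(j_{k}+1),c_{k}$. Fix a color
$c$, and give a factor $3/2$ to each draw of $c$ as an old color. The weighted
probability of these words is at most
\[
  \frac1m\Bigl(1+\frac3{2m}\sum_{t\ge0}\Bigl(\frac{k+1/2}{m}\Bigr)^{t}\Bigr)
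  =\frac1m\Bigl(1+\frac3{2s-1}\Bigr)\le\frac1m\Bigl(1+\frac3s\Bigr).
\]
The product over all stages is at most $m^{1-m}m^{3}\le m^{3}\eps$. Summing over
$c$, the probability that $\cF$ holds and some color is drawn more than $\kappa$
times in $(0,\sigma_{m-1}]$ is at most $m^{4}(2/3)^{\kappa}\eps$.

On the rest of the event in (b), $\cF$ holds and
$\sigma_{m-1}+\kappa<\zeta\le e^{\kappa}$. By~\eqref{e.rank}, the $\kappa$ times
ending with $\zeta$ form a lull. It starts after the stopping time
$\sigma_{m-1}$, so this case has probability at most
$\Prob(\cF)e^{\kappa}e^{-3\kappa}$. For large $m$ the two bounds add up to at
most $e^{-\kappa/3}\eps$.
\end{proof}

Call a nonempty word \df{balanced} if no color occurs in it more than $3\kappa$
times. A word $w$ of length $m^{2}$ is a \df{barrier} if for some balanced word
$z$, no white path crosses from left to right the rectangle whose columns are
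colored by $z$ and whose rows are colored by $w$.

\begin{lemma}\label{l.barrier}
A random word of length $m^{2}$ is a barrier with probability at most
$m^{-(1-o(1))m^{2}}$.
\end{lemma}

\begin{proof}
Put $\mu=3\kappa$. Fix a balanced $z$, whose length is at most $\mu m$, and let
$w$ admit no crossing. Let $V_{j}$ be the set of columns that are reached in row
$j$ from the first column of the rectangle, together with a fictitious colorless
column 0. Put $V_{0}=\{0\}$. Let $d_{j}\ge0$ be least such that column
$\max V_{j-1}+d_{j}$ has color $w_{j}$. It exists, since otherwise there would
be a crossing. In passing from $V_{j-1}$ to $V_{j}$, at most $\mu$ columns are
lost and at least $d_{j}-1$ are gained. Hence
\[
  \sum_{j}d_{j}\le(\mu+1)m^{2}+\mu m\le2\mu m^{2}.
\]
Given $z$, the numbers $d_{j}$ determine $w$ letter by letter. So there are at
most $\binom{(2\mu+1)m^{2}}{m^{2}}\le(e(2\mu+1))^{m^{2}}$ such words $w$. There
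are at most $m^{\mu m+1}$ choices of $z$. Both numbers are $m^{o(m^{2})}$.
\end{proof}

Let $L_{*}$ be as in Lemma~\ref{l.upper}, and put $n_{*}=m^{4}(\kappa L_{*}+2)$,
so that $n_{*}\le e^{\kappa/10}$. The \df{windows} are the intervals of rows
$W_{k}=(km^{2},(k+1)m^{2}]$ contained in $(0,L_{*}]$.

\begin{lemma}\label{l.climb}
Fix $Y$ such that at most $m^{4}$ windows are barriers. Let $A_{0}$ be ripe,
with $f_{0}\ge0$. Then the probability that $f_{i}<L_{*}$ for all $i\le n_{*}$
is at most $(2+o(1))m^{5}\eps$.
\end{lemma}

\begin{proof}
We may delete from $A_{0}$ the rows below $j_{m-1}$; it remains ripe. Then, as
long as the process lives, two consecutive ranks $m-1$ bring the top above
$f_{0}$. Indeed, after the first the top is above $j_{m-1}$. At the second, the
rows from the old top to the row just above the new top contain all colors,
while $c_{m-1}$ does not occur in $(j_{m-1},f_{0}+1]$. So by
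Lemma~\ref{l.short}, from any nonempty state the top gets to $L_{*}$ or higher
within $\kappa L_{*}+2$ steps with probability at least $3/(4m^{2})$. The
probability of living until time $n_{*}$ without doing so is thus at most
$e^{-3m^{2}/4}\le\eps$. It remains to bound the probability of dying by time
$n_{*}$ with all tops below $L_{*}$.

\emph{Regular times.} Put $\xi_{t}=\rho_{t}-1$ if $t$ is high, and $\xi_{t}=-1$
otherwise. Call a time $i$ \df{regular} if the following hold within $[1,i]$.
\begin{enumerate}
\item[(R1)] There is no lull.
\item[(R2)] On every interval of at least $m$ times, the average of $\xi_{t}$ is
at least $m/2-m^{3/4}$.
\item[(R3)] If $i\ge m^{4}$, three consecutive ranks among the first $m^{4}$
equal $m-1$.
\item[(R4)] No color is drawn more than $\kappa$ times during $6m$ consecutive
times.
\end{enumerate}
If $n_{*}$ is regular, so are all earlier times. Using Hoeffding's inequality
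for (R2), the probability that $n_{*}$ is not regular is at most
\[
  n_{*}e^{-3\kappa}+n_{*}^{2}e^{-\sqrt m/2}+e^{-m/4}
  +n_{*}m\,6^{\kappa}/\kappa!\ \le\ 1/n_{*}.
\]
Let $i<\zeta$ be regular. By (R1) and~\eqref{e.high}, $f_{s-1}$ increases along
the high times $s\le i$. By (R3), it is nonnegative for those with $s\ge m^{4}$.
By (R2) and~\eqref{e.high},
\begin{equation}\label{e.speed}
  f_{s'-1}-f_{s-1}\ge(m/2-m^{3/4})(s'-s)
  \quad\text{for high $s,s'\le i$ with $s'-s\ge m$.}
\end{equation}

\emph{The window of a record.} Let $i>2m^{4}$ be a regular record with
$f_{i}<L_{*}$. Let $s'$ be the last high time up to $i$, and put $W(i)=W_{k}$
for $k=\flo{f_{s'-1}/m^{2}}-1$. Choose a high time $s\in(i-5m-\kappa,i-5m]$.
By~\eqref{e.speed}, $f_{s'-1}-f_{s-1}\ge2m^{2}$, so
\[
  W(i)\subset(f_{s-1},f_{s'-1}]\subset(0,L_{*}].
\]
Consequently a white path from $\{0\}\times A_{0}$ to $(s'-1,f_{s'-1})$ crosses
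the rows $W(i)$ from bottom to top within the columns $(i-6m,i]$. Moreover,
\eqref{e.speed} and $i-s'<\kappa$ show that any one window equals $W(i)$ for at
most $(2+o(1))m$ values of $i$.

Call such a record $i$ \df{safe} if $W(i)$ is not a barrier. All other records
$i\le n_{*}$ with $f_{i}<L_{*}$ are \df{unsafe}. Both properties are determined
at time $i$. Counting early times, irregular times and barriers, we see that the
expected number of unsafe records is at most
\[
  (2m^{4}+1)+1+(2+o(1))m\cdot m^{4}=(2+o(1))m^{5}.
\]

\emph{The last record.} By Lemmas~\ref{l.ripe} and~\ref{l.death}(a), the
probability that some unsafe record is the last record is at most
$(2+o(1))m^{5}\eps$. Now suppose that the last record $i$ is safe and
$\zeta\le n_{*}$. A white left-to-right crossing of $(i-6m,\zeta]\times W(i)$
would meet the bottom-to-top crossing found above, and $A_{\zeta}$ would be
nonempty. So there is none. As $W(i)$ is not a barrier, the word of the columns
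$(i-6m,\zeta]$ is not balanced. By (R4), some color is drawn more than $2\kappa$
times in $(i,\zeta]$. By Lemma~\ref{l.death}(b), summed over $i$, this case has
probability at most $n_{*}e^{-\kappa/3}\eps\le\eps$.
\end{proof}

\begin{lemma}\label{l.beta}
$\beta\ge(1-o(1))\bar\beta$.
\end{lemma}

\begin{proof}
Starting again from a single point, as in the definition of $S$, loses far more
than $\eps$. We therefore use instead
\[
  T(w)=\inf\frac{P_{xy}(w'w)}{P_{xy}(w')},
\]
where the infimum is over $x\ne y$ and the words $w'$ that contain all colors.
Directly from the definition, $T$ is supermultiplicative, does not increase when
its argument is prolonged, and satisfies $S(w'w)\ge S(w')T(w)$ for such $w'$.

To bound the ratio, condition on the columns up to the first one in which the
last row of $w'$ is reached, and move the point reached in that row to $(0,0)$.
By Lemma~\ref{l.ripe}, the set $A_{0}$ of rows alive in this column is ripe. Its
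nonnegative elements form the interval $[0,f_{0}]$. One more record suffices to
reach row 1, so by Lemma~\ref{l.death}(a), $T\ge a:=1-2\eps$ on single letters.

Now let the rows above $w'$ be colored by $Y(1),Y(2),\ldots$. If the process
reaches row $L_{*}$ by time $n_{*}$ and dies later, then one of the points
$(i,0)$, $0\le i\le n_{*}$, reaches row $L_{*}$ but not every higher row. Given
$Y$, this has probability at most $(n_{*}+1)Q_{L_{*},\infty}$, whatever
$w',x,y$ and the exposed columns are. So by Lemma~\ref{l.climb} there is a
number $b=1-(2+o(1))m^{5}\eps$ such that $T_{\infty}\ge b$, unless more than
$m^{4}$ windows are barriers or $(n_{*}+1)Q_{L_{*},\infty}>\eps$. The windows
are independent. By Lemma~\ref{l.barrier}, \eqref{e.Q} and
Lemma~\ref{l.upper}(a),
\begin{align*}
  \Prob(T_{\infty}<b)
  &\le\bigl(L_{*}m^{-(1-o(1))m^{2}}\bigr)^{m^{4}}
     +(n_{*}+1)m^{2}e^{-m^{7}}/\eps\\
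  &\le\exp\bigl(-(1-o(1))m^{6}\ln m\bigr).
\end{align*}
By~\eqref{e.renewF}, $\sup_{h}\EE T_{h}^{-\lambda}<\infty$ whenever
$(ab)^{-\lambda}\Prob(T_{\infty}<b)<1$. This holds for some
\[
  \lambda=\frac{(1-o(1))m^{6}\ln m}{2m^{5}\eps}=(1-o(1))\bar\beta .
\]
Finally, let $\tau$ be least such that $Y(1)\cdots Y(\tau)$ contains all colors.
By Lemma~\ref{l.basic}(a), $S_{\tau}\ge1/(4m)$, and so
$S_{h}\ge T(Y(\tau+1)\cdots Y(\tau+h))/(4m)$. Since $\tau$ is a stopping time,
$\sup_{h}\EE S_{h}^{-\lambda}<\infty$.
\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $m$ be large. By Lemmas~\ref{l.cyclic} and~\ref{l.upper}, we have
$2\le\beta\le\bar\beta$, there is percolation, and $q(n)\le n^{1-\beta+o(1)}$.
Lemmas~\ref{l.finite} and~\ref{l.lower} give $q(n)\ge n^{1-\lambda-o(1)}$ for
every $\lambda>\beta$. So the first assertion holds with $\alpha_{m}=\beta-1$.
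The second follows from Lemma~\ref{l.beta}, since
\[
  \bar\beta=\tfrac12m(m-1)^{m-1}\ln m=(1+o(1))\frac{m^{m}\ln m}{2e}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.all}]
Choose $\lambda$ with $\bar\beta<\lambda<\alpha+1$. By Lemmas~\ref{l.cyclic}
and~\ref{l.basic}(c), $\EE(S_{mk}^{*})^{-\lambda}>1$ for large $k$.
Lemma~\ref{l.lower} then gives $q(n)\ge n^{-\alpha}$ for all large $n$. Since
$q$ is decreasing, a constant factor takes care of the remaining $n$.
\end{proof}

\end{document}
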